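\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{{\mathbb{T}^2}}
\newcommand{\s}{{\mathbb{S}^2}}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\h}{h_{\mathrm{top}}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{odd}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[defn]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Riemannian geodesic flows of zero entropy]{Riemannian geodesic flows of surfaces with zero entropy and large ergodic components}
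\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth Riemannian metrics on the 2-sphere and the 2-torus whose geodesic flows have zero topological entropy and open ergodic components. They exist arbitrarily $C^\infty$-close to the round and to the flat metric, and on both surfaces two components can have nearly full measure. Thus zero entropy does not imply integrability in the Riemannian category. The examples come from two realization theorems. First, if every geodesic of a Riemannian 2-sphere has conjugate points, then the geodesic flow of every nearby reversible Finsler metric is smoothly conjugate, on the whole unit bundle, to a Riemannian geodesic flow. Second, small reversible perturbations inside the elliptic tubes of certain tori of revolution are realized by Riemannian metrics which remain integrable elsewhere.
\end{abstract}

\maketitle

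\section{Introduction and main results}

We begin with some terminology. All metrics are $C^\infty$, and the words ``small'' and ``close'' refer to the $C^\infty$ topology.

\begin{defn}
Let $H:T^*M\to[0,\infty)$ be the dual norm of a Finsler metric on a closed surface $M$. The canonical 1-form restricts to a contact form on $\{H=1\}$. Its Reeb flow is the \emph{geodesic flow}, and its normalized volume is the \emph{Liouville measure}. The metric is \emph{reversible} if $H(-\xi)=H(\xi)$. An \emph{open ergodic component} is a non-empty, open, invariant set on which the geodesic flow is ergodic for the Liouville measure.
\end{defn}

Given a Riemannian metric $g$, we write $Y$ for its unit cotangent bundle, $\alpha$ for the contact form and $\iota(\xi)=-\xi$ for the flip. ``Even'' and ``odd'' refer to $\iota$. Radial projection identifies the contact form of $H$ with $e^h\alpha$, where $e^{-h}=H|_Y$. So the reversible Finsler metrics near $g$ correspond to the small even functions $h$ on the 3-manifold $Y$. The Riemannian metric $e^{2\sigma}g$ corresponds to $h=\sigma$, a function of the base point alone.

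A closed orientable surface whose geodesic flow has zero topological entropy $\h$ is a sphere or a torus. The basic question about such flows is how close they are to being integrable. Katok \cite{K1} and Schr\"oder \cite{S} showed that Finsler metrics can be far from integrable. Their constructions change the Hamiltonian freely on a part of phase space, which a Riemannian metric does not allow: a change near one point affects the geodesics in all directions. To our knowledge, all previously known Riemannian surfaces of zero entropy are integrable. We show that the phenomena found by Katok and Schr\"oder occur for Riemannian metrics on both surfaces.

\subsection{The 2-sphere}

Katok found reversible Finsler metrics near the round one with $\h=0$ and with two ergodic components of nearly full measure. Schr\"oder \cite{S} proved that one cannot go on to a single component: if a reversible metric on $\s$ has at least two closed geodesics, and every geodesic has conjugate points, then a dense orbit forces $\h>0$. Under the same hypothesis on conjugate points, we show that reversible Finsler metrics near a Riemannian one have no new dynamics at all.

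\begin{thm}\label{real sphere}
Let $g$ be a Riemannian metric on $\s$ such that every geodesic has a pair of conjugate points. For every sufficiently small even $h\in C^\infty(Y)$ there are $\sigma\in C^\infty(\s)$ and a diffeomorphism $\psi$ of $Y$, commuting with $\iota$, such that
\[ \psi^*(e^\sigma\alpha)=e^h\alpha . \]
Moreover, $(\sigma,\psi)\to(0,\id)$ as $h\to0$. If $h$ is invariant under a finite group of isometries of $g$, then $\sigma$ can be chosen invariant and $\psi$ equivariant.
\end{thm}

In other words, the geodesic flow of every reversible Finsler metric near $g$ is smoothly conjugate, preserving time and Liouville measure, to that of a Riemannian metric near $g$. The hypothesis holds for all metrics of positive curvature.

The closest earlier result is due to Liu, Liu, Ures and Zhang \cite{LLUZ}. For the round metric, they realize any small perturbation of a local return map, on a small transverse disc, by a conformal change. This yields metrics of positive Liouville entropy. It leaves the remaining geodesics uncontrolled, so it cannot bound the entropy from above. Theorem \ref{real sphere} prescribes the whole flow, and gives the following.

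\begin{thm}\label{ex sphere}
Let $\e>0$. Arbitrarily close to the round metric on $\s$ there are Riemannian metrics with $\h=0$ which have two open ergodic components of total Liouville measure greater than $1-\e$.
\end{thm}

These metrics have positive curvature, so by the solution of Weyl's problem they are carried by smooth strictly convex surfaces in $\R^3$. Every continuous first integral is constant on each of the two components. By Schr\"oder's theorem, ergodicity on the whole unit bundle is impossible for such metrics.

\begin{remark}
Theorem \ref{real sphere} also produces many integrable metrics. If $h$ is any small function on the projective plane of unoriented great circles, then $h$ is a first integral of the Reeb flow of $e^h\alpha$. Each of these flows is conjugate to a Riemannian geodesic flow.
\end{remark}

\subsection{The 2-torus}

On the torus, zero entropy is much more restrictive. Glasmachers and Knieper \cite{GK} showed that it forces invariant Lipschitz graphs of minimal geodesics in every asymptotic direction. The gaps between these graphs are the \emph{elliptic tubes} of \cite{S}, and Schr\"oder built Finsler metrics which are ergodic on most of a tube. For Riemannian metrics one might expect rigidity instead, because a perturbation aimed at a tube meets all the graphs and has to preserve them. The persistence of invariant tori is the hypothesis of rigidity results for Liouville metrics such as \cite{He}. Nevertheless we have:

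\begin{thm}\label{ex torus}
\begin{enumerate}
\item Arbitrarily close to the flat square torus there are Riemannian metrics with $\h=0$ which have open ergodic components.
\item For every $\e>0$ there is a Riemannian metric on $\T$ with $\h=0$ which has two open ergodic components of total Liouville measure greater than $1-\e$.
\end{enumerate}
\end{thm}

This rests on a second realization theorem. Let $\ell=2\pi/q$ with $q$ a positive integer, and let $0<b<L/2$. A \emph{torus with a spherical zone} is $\R/L\Z\times\R/\ell\Z$ with a metric
\[ g=f(x)^2(dx^2+dy^2),\qquad f(x)=\frac1{\cosh x}\ \text{ for }|x|\le b, \]
where $f\le c_1:=f(b)$ outside $[-b,b]$. We write covectors as $p\,dx+c\,dy$, so that $c:Y\to\R$ is Clairaut's integral.

\begin{thm}\label{real torus}
Let $g$ be a torus with a spherical zone, let $I\subset(c_1,1)$ be a compact interval, and put $K=\{|c|\in I\}\subset Y$. For every sufficiently small even $h\in C^\infty(Y)$ supported in $K$, there is a Riemannian metric $g'$ whose geodesic flow is smoothly orbit equivalent to a flow on $Y$ with the following properties.
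\begin{enumerate}
\item On $K$ it is the Reeb flow of $e^h\alpha$.
\item On the closure of $Y-K$ it has $c$ as a first integral and has zero topological entropy.
\end{enumerate}
As $h\to0$, the metric $g'$ tends to $g$ and the equivalence tends to the identity.
\end{thm}

All our examples are $C^\infty$; we prove nothing about real-analytic metrics.

The proof of Theorem \ref{real sphere} uses the Nash--Moser theorem, as do Guillemin's construction of Zoll metrics \cite{Gu} and \cite{LLUZ}. The linearized equation is solved with the fibrewise Fourier analysis of Guillemin and Kazhdan \cite{GuK} and a form of the commutator formula of Pestov and Uhlmann \cite{PU}. For the relation between conjugate points and fibrewise holomorphic distributions see \cite{BLP}. The proof of Theorem \ref{real torus} is a surgery on the transport twistor space of Bohr and Paternain \cite{BP}. The metric is then recovered from holomorphic discs, a method introduced by LeBrun and Mason \cite{LM} for Zoll surfaces.

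\medskip
{\bf Structure of this paper.} Section \ref{examples} derives the examples from the realization theorems. Theorem \ref{real sphere} is proved in Section \ref{sphere}. Section \ref{twistor} recovers metrics from deformed twistor spaces, and Section \ref{torus} proves Theorem \ref{real torus}. A gluing lemma is deferred to Appendix \ref{app}.

\section{Examples with large ergodic components}\label{examples}

We use the following special case of \cite[Theorem A]{K1}; see also \cite[Theorem 2.1]{S}.

\begin{thm}[Katok]\label{katok}
Let $H_0$ be a dual Finsler norm and $H_1$ a Hamiltonian, homogeneous of degree one, which commutes with $H_0$. Let $U$ be an open cone, invariant under both Hamiltonian flows, on which both flows are periodic and their generators are linearly independent. For all $k$ and $\e>0$ there is a function $H$ on $U$, homogeneous of degree one, such that:
\begin{enumerate}
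\item $H$ is $\e$-close to $H_0$ in $C^k$ on $U\cap\{H_0=1\}$;
\item $H$ agrees to infinite order along $\partial U$ with $H_0+\tau H_1$, where $|\tau|\le\e$;
\item the flow of $H$ on $U\cap\{H=1\}$ is ergodic and has no closed orbit.
\end{enumerate}
\end{thm}

Let $g$ be a torus with a spherical zone, or the round sphere in Mercator coordinates $(x,y)$; in the latter case put $c_1=0$. The rotations in $y$ act freely on $Y$. We shall use the following fact.
\begin{itemize}
\item[$(*)$] A smooth flow on a compact rotation-invariant region of $Y$ which commutes with the rotations has zero topological entropy.
\end{itemize}
Indeed, the quotient is a flow on a surface and has zero entropy, and a circle extension does not raise the entropy \cite{Bo}.

\begin{lemma}\label{finsler}
Let $I\subset(c_1,1)$ be a compact interval and $J$ an open interval with closure in the interior of $I$. There are arbitrarily small even functions $h$, supported in $\{|c|\in I\}$, such that the Reeb flow of $e^h\alpha$ has $\h=0$ and is ergodic on each of the sets $\{\pm c\in J\}$.
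\end{lemma}

\begin{proof}
We follow \cite[Section 2]{S}. Let $H_0$ be the dual norm of $g$, let $H_1$ generate the rotations, and put $U=\{H_1/H_0\in J\}$. The geodesics in $U$ are images of great circles other than the equator, so Theorem \ref{katok} applies. Extend $H$ to $\{H_1\ge0\}$ by $H_0+\tau\chi(H_1/H_0)H_1$, where $\chi$ is supported in $I$ and equals $1$ near $\overline J$. Extend it evenly to $\{H_1\le0\}$, and put $h=-\log H|_Y$.

On $\{|c|\notin J\}$ the entropy vanishes by $(*)$. On $\{c\in\overline J\}$ the annulus $\{x=0,\ p>0\}$ is a global cross-section. The return map has no interior periodic point and rotates the boundary circles. Hence it has no horseshoe, and its entropy vanishes by \cite{K2}. The set $\{-c\in\overline J\}$ is symmetric to this one.
\end{proof}

\begin{proof}[Proof of Theorems \ref{ex sphere} and \ref{ex torus}]
On the round sphere, choose $J$ so that $\{|c|\in J\}$ has measure greater than $1-\e/2$, and apply Theorem \ref{real sphere} to the functions of Lemma \ref{finsler}. This proves Theorem \ref{ex sphere}.

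On a torus with a spherical zone, apply Theorem \ref{real torus} instead. A smooth orbit equivalence between non-singular flows preserves zero entropy, invariant sets and null sets. So $g$ is a limit of Riemannian metrics with $\h=0$ and two open ergodic components, whose total measure tends to that of $\{|c|\in J\}$. It remains to choose $g$.

For (2), take $q=1$, $b$ large and $L=2b+1$. Then $c_1$ and the area outside the zone are small, so $\{|c|\in J\}$ has nearly full measure for suitable $J$. For (1), fix a smooth $2\pi$-periodic function $v$ with $v(t)=t^2$ on $[-1,1]$ and $v\ge1$ on $[1,2\pi-1]$. Take $L=\ell=2\pi/q$, $b=1/q$ and $f(x)=1/\cosh(\sqrt{v(qx)}/q)$. After rescaling by $q$, these metrics converge to the flat metric on $\R^2/2\pi\Z^2$ as $q\to\infty$.
\end{proof}

\section{Realization in the case of the 2-sphere}\label{sphere}

Let $g$ be as in Theorem \ref{real sphere}. For $\sigma\in C^\infty(\s)$ let $X_\sigma$ be the Reeb field of $e^\sigma\alpha$ and $\phi^t_\sigma$ its flow; we drop the index when $\sigma=0$. Let $V$ generate the rotation of the fibres of $Y$. Every distribution on $Y$ has a Fourier series $u=\sum u_k$ with $Vu_k=iku_k$. We denote by $S^+,S^-,S^0$ the projections to $k>0$, $k<0$ and $k=0$. They are bounded on all Sobolev spaces.

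Recall from \cite{GuK} that $X_\sigma=\eta_++\eta_-$, where $\eta_\pm$ shifts $k$ by $\pm1$. If the metric is $e^{2\nu}|dz|^2$ and $\theta$ is the fibre angle, then
\begin{equation}\label{eta}
\eta_-(ue^{ik\theta})=e^{-(k+1)\nu}\,\partial_{\bar z}(e^{k\nu}u)\,e^{i(k-1)\theta}.
\end{equation}
The linearization of our problem is the operator
\[ L_\sigma:C^\infty_\od(Y)\times C^\infty(\s)\to C^\infty_\ev(Y),\qquad L_\sigma(v,\tau)=X_\sigma v+\tau . \]
We construct a family of right inverses which is smooth tame in the sense of Hamilton \cite{Ha}. We use freely that products, compositions, inverses of diffeomorphisms and finite-time flows are smooth tame operations. We work with complex-valued functions and take real parts at the end.

\begin{lemma}\label{coker}
An even distribution $u$ with $Xu=0$ and $u_0=0$ vanishes.
\end{lemma}

\begin{proof}
Let $k\ge2$ be even and suppose $u_{k-2}=0$. Then $\eta_-u_k=0$. By \eqref{eta}, $u_k$ defines a holomorphic $k$-differential on the sphere, so $u_k=0$. For negative $k$ apply this to $\bar u$.
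\end{proof}

For $\xi\in T_z^*Y$ with $\xi(X)=0$ put
\begin{equation}\label{jacobi}
j_\xi(t)=\xi\big(d\phi^{-t}\,V(\phi^tz)\big).
\end{equation}
The fields $X,V,[X,V]$ form a frame, and $[X,[X,V]]=-K_gV$, where $K_g$ is the curvature. Hence $\xi\mapsto j_\xi$ is an isomorphism onto the solutions of the Jacobi equation $j''+K_gj=0$. If the geodesic has conjugate points and $\xi\ne0$, then $j_\xi$ has a zero by Sturm's theorem, so it takes both signs. This is the only use of the hypothesis.

\begin{lemma}\label{parametrix}
For $\sigma$ near $0$ there is a smooth tame family of linear maps $R_\sigma$ with $L_\sigma R_\sigma=1-Q_\sigma$, where $Q_\sigma$ has a kernel in $C^\infty(Y\times Y)$ which is a smooth tame function of $\sigma$.
\end{lemma}

\begin{proof}
If $v$ is odd, then $X_\sigma S^\pm v$ and $S^\pm X_\sigma v$ differ only in the mode $k=0$. Hence, for every $v\in C^\infty(Y)$,
\begin{equation}\label{comm}
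(S^\pm X_\sigma v)_\ev=L_\sigma\big(S^\pm v_\od,\,-S^0X_\sigma S^\pm v_\od\big).
\end{equation}
For a compactly supported probability measure $m$ on $\R$ put $A_\sigma^mu=\int u\circ\phi_\sigma^{-t}\,dm(t)$. Then
\begin{equation}\label{cobound}
u-A^m_\sigma u=X_\sigma\iint_0^tu\circ\phi_\sigma^{-t'}\,dt'\,dm(t).
\end{equation}

To each non-zero covector $\xi$ we assign two measures $m^\pm$ and a small closed conic neighbourhood $C$.
\begin{enumerate}
\item[(a)] If $\xi(X)\neq0$, we choose $C$ disjoint from $\{\xi(X)=0\}$, and let $m^\pm$ be a smooth density supported near $t=0$.
\item[(b)] If $\xi(X)=0$, we let $m^\pm$ be the Dirac mass at a time $t^\pm$ with $\pm j_\xi(t^\pm)<0$. We choose $C$ so that the cotangent lift of $\phi^{t^\pm}$ maps it into $\{\pm\xi(V)<0\}$.
\end{enumerate}
The interiors of finitely many of these cones $C_i$ cover $T^*Y-0$. Write $1=\sum B_i$ with pseudodifferential operators $B_i$ of order zero microsupported in $C_i$. For even $h$ we have $h=S^0h+\sum_{i,\pm}(S^\pm B_ih)_\ev$. Applying \eqref{cobound} to $u=B_ih$, and then \eqref{comm}, gives $h=L_\sigma R_\sigma h+Q_\sigma h$ with an explicit smooth tame $R_\sigma$ and
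\[ Q_\sigma h=\sum_{i,\pm}\big(S^\pm A_\sigma^{m_i^\pm}B_ih\big)_\ev . \]

Consider one term and drop the indices. In case (a) put $B'=0$. In case (b) choose $B'$ of order zero, microsupported in $\{\pm\xi(V)<0\}$ and microlocally equal to $1$ near the image of $C$. Then $S^\pm B'$ is a fixed smoothing operator. Terms containing a fixed smoothing factor have smooth tame kernels, so it remains to consider $(1-B')A^m_\sigma B$. Up to such terms, its kernel is a finite sum of coordinate expressions
\[ \int e^{i(u-z)\cdot\xi+i(\phi_\sigma^{-t}(z)-u')\cdot\xi'}\,a(u,\xi)\,\chi(z)\,\tilde a(u',\xi')\,dz\,dm(t)\,d\xi\,d\xi' . \]
Here $a,\tilde a$ are fixed symbols of order zero, and the supports in $u,z,u'$ are small. The gradient of the phase, in $(z,t)$ in case (a) and in $z$ in case (b), is at least a constant times $|\xi|+|\xi'|$ when this sum is large. This holds uniformly for $\sigma$ near $0$.

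Integrate by parts $N$ times, and estimate the products of derivatives of $\phi_\sigma$ by interpolation. This bounds the integral in $(z,t)$ by
\[ C_N\,(1+\|\phi_\sigma\|_{C^{N+1}})\,(1+|\xi|+|\xi'|)^{-N}. \]
With $N=k+7$ we obtain a tame bound for the $C^k$ norm of the kernel. Each derivative with respect to the flow, in a direction $\dot\phi$, inserts a factor $i\dot\phi(z)\cdot\xi'$ and costs one more integration by parts. So all derivatives in $\sigma$ are tame as well.
\end{proof}

\begin{prop}\label{rightinv}
For $\sigma$ near $0$, $L_\sigma$ has a smooth tame family of right inverses.
\end{prop}

\begin{proof}
The range of $L_0$ contains that of $1-Q_0$, so it is closed and of finite codimension. Its annihilator is zero by Lemma \ref{coker}. Thus $L_0$ is onto.

The operator $1-Q_0$ is Fredholm of index zero on $C^0_\ev(Y)$. Choose $Q'$ of finite rank, with smooth kernel, such that $1-Q_0+Q'$ is invertible, and write $Q'=L_0R'$ with $R'$ of finite rank and smooth kernel. Then $L_\sigma(R_\sigma+R')=1-Q'_\sigma$, where $Q'_\sigma$ has a smooth tame kernel and $1-Q'_\sigma$ is uniformly invertible on $C^0_\ev(Y)$ for $\sigma$ near $0$. If $u=h+Q'_\sigma u$, then
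\[ \|u\|_{C^k}\le\|h\|_{C^k}+C_k(1+\|\sigma\|_{C^{k+k_0}})\|h\|_{C^0} \]
with $k_0$ independent of $k$. So the inverse is tame, and it is smooth tame by \cite[Theorem II.3.1.1]{Ha}. The required family is $(R_\sigma+R')(1-Q'_\sigma)^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{real sphere}]
We use the Nash--Moser theorem in the form \cite[Theorem III.1.1.3]{Ha}: a smooth tame map between tame Fr\'echet spaces, whose derivative has a smooth tame family of right inverses, has a smooth local right inverse through each point.

Contact vector fields commuting with $\iota$ correspond, via $\alpha$, to odd functions. For $u\in C^\infty_\od([0,1]\times Y)$ let $\psi_t$ be the contact isotopy generated by $u$, and define the even function $P(u,\sigma)$ by
\[ \psi_1^*(e^\sigma\alpha)=e^{P(u,\sigma)}\alpha . \]
The map $P$ is smooth tame and $P(0,0)=0$. Given an odd $v$, let $W$ be the contact vector field with $e^\sigma\alpha(W)=v$. Varying the generator of $\psi_t$ in the direction $(\psi_t\psi_1^{-1})_*W$ varies $\psi_1$ by $W\circ\psi_1$. The Lie derivative of $e^\sigma\alpha$ along $W$ is $(X_\sigma v)e^\sigma\alpha$. So if $\sigma$ also varies by $\tau$, then $P$ varies by $L_\sigma(v,\tau)\circ\psi_1$. By Proposition \ref{rightinv}, the Nash--Moser theorem applies.

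Given a finite group of isometries, restrict $P$ to invariant functions and average the right inverses over the group.
\end{proof}

\section{Twistor forms and Riemannian metrics}\label{twistor}

From now on we argue along a sequence of perturbations tending to zero. An object is \emph{small} if it tends to zero in $C^\infty$ on compact subsets of a fixed domain. Since the topologies are metrizable, this suffices. \emph{Flat} means vanishing to infinite order.

Let $M$ be a torus or a cylinder with coordinate $z=x+iy$ and metric $f^2|dz|^2$; in this section $f$ may depend on both variables. Put
\[ Z=M\times\{\mu\in\C:|\mu|\le1\},\qquad \lambda=\frac f2\big(\mu^{-1}dz+\mu\,d\bar z\big),\qquad\Om=d\lambda . \]
Then $\partial Z=Y$, the form $\lambda$ restricts to $\alpha$, and $\iota$ extends by $\mu\mapsto-\mu$. One checks that $\Om$ is odd, that $\Om\wedge\Om=0$, and that $\mu^2\Om$ is smooth on $Z$. The product of $\mu^2\Om$ with its conjugate is $1-|\mu|^4$ times a volume form.

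\begin{defn}
A \emph{twistor form} on an open subset of $Z-\{\mu=0\}$ is a smooth, closed, complex 2-form $\Om'$ with $\Om'\wedge\Om'=0$ whose pull-back $\om'$ to $\partial Z$ is real.
\end{defn}

Where $\Om'\ne0$, its kernel is an involutive complex plane field. Where $\Om'\wedge\overline{\Om'}\neq0$, this kernel is the $(0,1)$-bundle of a complex structure for which $\Om'$ is holomorphic. For $\Om$ this gives the transport twistor space \cite{BP}, and the fibres of $Z\to M$ are holomorphic discs.

The complex structure degenerates along $\partial Z$, and we need an elementary version of the local blow-downs of \cite{BMP}. The \emph{blow-up} of $\C^2$ along $\R^2$ is the map
\[ \R^2\times S^1\times[0,\infty)\to\C^2,\qquad(\gamma,e,t)\mapsto\gamma+ite . \]
It identifies tensors which are flat along the boundary with smooth tensors on $\C^2$ which are flat along $\R^2$, continuously in both directions. We also allow the real coordinates to be circle-valued.

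\begin{lemma}\label{boundary}
Let $O'\Subset O\subset\partial Z$ be open, and let $\gamma=(\gamma_1,\gamma_2)$ be real functions on $O$ with $d\alpha=d\gamma_1\wedge d\gamma_2$.
\begin{enumerate}
\item The map $\gamma$ has a complex-valued extension $\Gamma$ with $\Om-d\Gamma_1\wedge d\Gamma_2$ flat along $O$. Near $O$, any such $\Gamma$ lifts to a local diffeomorphism into the blow-up.
\item Let $\Om'$ be a twistor form close to $\Om$, with $\om'=d\gamma_1'\wedge d\gamma'_2$ and $\gamma'$ close to $\gamma$. Then there is an embedding $\Phi$ of a collar of $O'$, close to the identity, such that $\gamma'\circ\Phi=\gamma$ on $O'$ and $\Phi^*\Om'-\Om$ is flat along $O'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\mu=e^{i\theta-\rho}$. Near $O$, the kernel of $\Om'$ has a frame $\Xi_1,\Xi_2$ with $\Xi_1\rho=1$ and $\Xi_2\rho=0$. Solve $\Xi_1\Gamma'=0$, $\Gamma'|_O=\gamma'$ in formal power series in $\rho$, and realize the solution by Borel's lemma. On $O$ we have $\Xi_2\in\ker\om'$, so $\Xi_2\Gamma'=0$ there. Since $[\Xi_1,\Xi_2]$ is a multiple of $\Xi_2$, it follows that $\Xi_2\Gamma'$ is flat. Thus $\Om'=u\,d\Gamma_1'\wedge d\Gamma'_2$ up to flat terms. Here $u=1$ on $O$, and $\Xi_1u$ is flat because $\Om'$ is closed. Hence $u-1$ is flat.

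For $\Om'=\Om$, the field $\Xi_1$ is a multiple of $\partial_{\bar\mu}$, so any $\Gamma$ as in (1) satisfies $\Gamma=\gamma+i\rho V\gamma+O(\rho^2)$. By \eqref{jacobi}, the functions $V\gamma_1,V\gamma_2$ are independent solutions of the Jacobi equation along each orbit. So the vector $V\gamma$ does not vanish and turns with non-zero speed. This proves (1).

The Taylor series of $\Gamma'$ is close to that of $\Gamma$. By the open mapping theorem we can choose $\Gamma'$ close to $\Gamma$. Their lifts to the blow-up are then close, and $\Gamma'\circ\Phi=\Gamma$ defines $\Phi$.
\end{proof}

\begin{prop}\label{reconstruct}
Let $M$ be a torus and $\Om'$ an odd twistor form on $Z-\{\mu=0\}$, such that $\mu^2\Om'$ is smooth on $Z$ and close to $\mu^2\Om$. Then there are a complex 1-form $\zeta$ on $M$ close to $f\,dz$, and a diffeomorphism $F$ of $\partial Z$ close to the identity, with
\[ F^*\om'=d\re(e^{-i\theta}\zeta). \]
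Hence $F$ maps the orbits of the geodesic flow of $g'=|\zeta|^2$ to the leaves of $\ker\om'$.
\end{prop}

\begin{proof}
\underline{Step 1} (a local model). Fix $z_0\in M$, with fibre $\Delta\subset Z$. For small $t$, the annulus $(\theta,t)\mapsto(z_0+tie^{i\theta},e^{i\theta})$ is transverse to $\ker d\alpha$ and $\ker\om'$, and $\iota$ acts on it by $(\theta,t)\mapsto(\theta+\pi,-t)$. We obtain Darboux coordinates on it for either form by keeping $\theta$ and integrating the density from $t=0$. Extending them along the leaves gives equivariant functions $\gamma,\gamma'$ as in Lemma \ref{boundary}, over a small disc $B\ni z_0$. By averaging, we may take $\Gamma,\Gamma'$, and hence $\Phi$, equivariant. Extend $\Phi$ inwards by an invariant cut-off. Replacing $\Om'$ by $\Phi^*\Om'$, we may assume in this local discussion that $\Om'-\Om$ is flat along $\partial Z|_B$.

After shrinking $B$, the lift of $\Gamma$ embeds a collar of $\partial Z|_B$. So $\Gamma$ maps the interior of this collar onto a wedge in $\C/2\pi\Z\times\C$ whose edge is a real annulus $R$. In these coordinates the complex structures $J,J'$ of $\Om,\Om'$ differ from the standard one by flat Beltrami tensors. Cutting off these tensors outside the wedge of a smaller disc $B'$ extends $J,J'$ to almost complex structures near $R$. Attach this neighbourhood of $R$ to the interior of $Z|_{B'}$. We obtain a 4-manifold with an involution and with close, invariant almost complex structures $J,J'$. It contains $\Delta$ as an embedded $J$-holomorphic disc with boundary on the totally real surface $R$.

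\underline{Step 2} (the discs persist). Contraction with $\Om$ identifies the holomorphic normal bundle of $\Delta$ with the bundle of 1-forms $u\,d\mu/(i\mu)$, where $u$ has at most a simple pole at $0$. The boundary condition is that $u$ be real on $|\mu|=1$. This Riemann--Hilbert problem has Maslov index $2$, so it is surjective \cite[Appendix C]{MS}. Invariant normal fields correspond to odd $u$, and the odd solutions are $u=a\mu^{-1}+\bar a\mu$ with $a\in\C$. They are determined by the motion of the centre of the disc.

By the implicit function theorem and elliptic regularity, for each $z$ near $z_0$ there is a unique invariant $J'$-holomorphic disc near $\Delta$ with centre $(z,0)$ and boundary on $R$. These discs form a smooth family close to the family of fibres. They therefore stay in the wedge, and lift to smooth discs in $Z$ close to the fibres. Conversely, any invariant holomorphic disc in $Z$ which is close to a fibre, with boundary in $\partial Z$, descends to such a disc. By uniqueness, the families obtained near finitely many points $z_0$ fit together. Parametrize each disc conformally, with its centre at $0$ and with $\partial_\mu$ of its $\mu$-component positive there. This defines an equivariant diffeomorphism $F$ of $Z$, close to the identity and holomorphic on each fibre.

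\underline{Step 3} (the metric). The kernel of $F^*\Om'$ contains $\partial_{\bar\mu}$. So $F^*\Om'=d\mu\wedge\beta_1+\beta_2$, where $\beta_j$ is a $j$-form on $M$ depending on $\mu$. As $F^*\Om'$ is closed, this dependence is holomorphic. The form $i\mu\beta_1$ is odd in $\mu$, has at most a simple pole at $0$, and is real for $|\mu|=1$. Hence $\beta_1=\frac12\partial_\mu(\mu^{-1}\zeta+\mu\bar\zeta)$ for a 1-form $\zeta$, which is close to $f\,dz$. The closed form $F^*\Om'-\frac12d(\mu^{-1}\zeta+\mu\bar\zeta)$ contains neither $d\mu$ nor $d\bar\mu$, so it is independent of $\mu$. Being odd, it vanishes.
\end{proof}

\section{Realization in elliptic tubes for the 2-torus}\label{torus}

Let $g,I,K,h$ be as in Theorem \ref{real torus}. By Proposition \ref{reconstruct}, it suffices to construct a twistor form with suitable boundary values. We shall transplant a piece of such a form from the sphere. The surrounding part of $Z$ is fibred by elliptic curves, and the transplant changes their periods. The main point is to make this change extend over the rest of $Z$.

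Write $\lambda=p\,dx+c\,dy$, which extends $p$ and $c$ to $Z$:
\[ p=\frac f2(\mu^{-1}+\mu),\qquad c=\frac{if}2(\mu^{-1}-\mu),\qquad\Om=dc\wedge\Big(dy-\frac cp\,dx\Big). \]
For fixed $x$, the function $c$ maps the open fibre conformally onto the complement of $[-f(x),f(x)]$ in the Riemann sphere, and $\im(c/p)>0$ there.

Fix a disc $D\subset\C$ with real centre $c_0$, and a number $c_2>c_1$, such that $I\subset D$ and $\overline D\cap\R\subset(c_2,1)$. We shall shrink $D$ slightly a few times. For $c\in D$ and $|x|\le b$ define $w\in\C/\ell\Z$ by
\[ w=y-\varphi,\qquad e^{i\varphi}=\frac{p\cosh x+ic\sinh x}{\sqrt{1-c^2}} . \]
At fixed $c$ we have $\partial_x\varphi=c/p$. By this equation we continue $w$ to the piece $W$ defined by $c\in D$ and by $x$ in a small neighbourhood of the interval $[b-L,b]\subset\R$. Then $\Om=dc\wedge dw$.

The map $(c,w)$ identifies $W$ with the blow-up of an open set $\widehat W\subset D\times\C/\ell\Z$ along the annulus
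\[ R=\{c,w\text{ real}\}. \]
Indeed, at interior points $\im w$ is strictly decreasing in $x$ for fixed $c$. On $\partial Z$ the functions $c,w$ are real and label the closed orbits. These orbits are images of great circles, so the vector $(Vc,Vw)$ turns exactly once along each, and Lemma \ref{boundary}(1) applies. The two ends $x=b$ and $x=b-L$ of $\widehat W$ are identified in $Z$ by
\[ N_0(c,w)=(c,w+\Theta(c)), \]
where $\Theta$ is holomorphic on $D$ and $\im\Theta>0$. For a holomorphic function $a(c)$ we put $N_a(c,w)=(c,w+\Theta(c)+a'(c))$. A map $T$ is called \emph{exact} if $T^*(c\,dw)-c\,dw$ is an exact form. Such a map preserves $dc\wedge dw$, so it is holomorphic. The maps $N_a$ are exact.

\begin{lemma}\label{darboux}
Let $O\subset\C\times\C/\ell\Z$ be pseudoconvex and $O'\Subset O$. Let $\Lambda$ be a smooth complex 1-form on $O$, close to $c\,dw$, with $d\Lambda\wedge d\Lambda=0$. Then there is an embedding $\Psi:O'\to O$, close to the identity, such that $\Psi^*\Lambda-c\,dw$ is the differential of a small function.
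\end{lemma}

\begin{proof}
The form $d\Lambda$ defines a complex structure close to the standard one. A strictly plurisubharmonic exhaustion of $O$ remains strictly plurisubharmonic on a fixed sublevel set containing $\overline{O'}$. On that set H\"ormander's $L^2$ estimates \cite{Ho} solve the new $\bar\partial$-equation with uniform bounds, and interior elliptic estimates give small solutions for small data. Apply this to the small $\bar\partial$-closed forms $\bar\partial c$, $\bar\partial w$ and $\Lambda^{0,1}$. After a small change of coordinates and subtraction of a small exact form, $\Lambda$ is then holomorphic for the standard structure. Finally, apply Moser's argument to $\Lambda_t=c\,dw+t(\Lambda-c\,dw)$, using the holomorphic vector field whose contraction with $d\Lambda_t$ is $c\,dw-\Lambda$.
\end{proof}

Fix a circle $C=\{|c-c_0|=r\}\subset D$ enclosing $I$. A function $a$ holomorphic near $C$ has a Laurent splitting $a=a^\inn+a^\out$, with $a^\inn$ holomorphic inside $C$ and $a^\out$ holomorphic outside and zero at $\infty$. The next lemma describes the changes of period which we can extend over $Z$.

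\begin{lemma}\label{outer}
To each $a^\out$ one can assign, real-linearly, an odd function $a$ with the following properties.
\begin{enumerate}
\item Outside $[-c_2,c_2]$ and the discs bounded by $\pm C$, the function $a$ is holomorphic, also at $\infty$. The difference $\mathcal La^\out:=a-a^\out$ extends holomorphically to $D$.
\item The function $a$ is smooth up to $[-c_2,c_2]$ from above and from below. The two boundary values have the same imaginary part, which vanishes on $[-c_1,c_1]$.
\end{enumerate}
The $C^k$ norms of these boundary values, and $\sup_D|\mathcal La^\out|$, are bounded by constants times $\sup_C|a^\out|$.
\end{lemma}

\begin{proof}
We put
\[ a(c)=a^\out(c)-a^\out(-c)+\frac1{\pi i}\int\frac{j(t)}{t-c}\,dt \]
with a real, even $j\in C_c^\infty(-c_2,c_2)$. The last term has boundary values $\pm j+i\mathcal Hj$, where $\mathcal H$ is the Hilbert transform. So we need $\mathcal Hj=u$ on $[-c_1,c_1]$, where $u(t)=\im(a^\out(-t)-a^\out(t))$.

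Choose even cut-offs $\chi_1,\chi_2:\R\to[0,1]$ supported in $(-c_2,c_2)$, with $\chi_1=1$ on $[-c_1,c_1]$ and $\chi_2=1$ near the support of $\chi_1$. The operator $Q=\chi_1\mathcal H(1-\chi_2)\mathcal H^{-1}\chi_1$ on $L^2(\R)$ has a smooth, compactly supported kernel. Suppose $Qv=v$. Since $\mathcal H$ is unitary, $\langle Qv,v\rangle=\|v\|^2$ forces $\chi_2\mathcal H^{-1}\chi_1v=0$. Then $\chi_1v$ and its Hilbert transform vanish on a common interval, so $\chi_1v=0$ and $v=0$. Hence $1-Q$ is invertible, and we take $j=\chi_2\mathcal H^{-1}\chi_1(1-Q)^{-1}\chi_1u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{real torus}]
Fix a compact interval $I'$ inside $C$ which contains $I$ in its interior, and put $\widehat K=R\cap\{c\in I'\}$.

\underline{Step 1} (transplanting from the sphere). Lift $h$ to a $\Z/q$-invariant function on the unit bundle of the round sphere, and let $\sigma,\psi$ be given by Theorem \ref{real sphere}. Extend $\psi$ equivariantly to the disc bundle, close to the identity. The metric $e^{2\sigma}g$ has the twistor form $d(e^\sigma\lambda)$. Hence
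\[ \Om_1=\psi^*d(e^\sigma\lambda)=\Om+d\vartheta,\qquad\vartheta=\psi^*(e^\sigma\lambda)-\lambda, \]
is a twistor form on $W\cap\{|x|<b\}$, with $\vartheta$ small and with boundary value $d(e^h\alpha)$.

On $\partial Z\cap\{c\notin I\}$ this boundary value is $dc\wedge dw$. Apply Lemma \ref{boundary}(2) there, with $\gamma=\gamma'=(c,w)$. Interpolate the resulting $\Phi$ linearly with the identity, in the coordinates of the blow-up, so that it is the identity near $K$ and away from $\partial Z$, and is unchanged near $\partial Z\cap\{c\notin I'\}$. On $\partial Z$ this map moves points along their orbits. So it preserves $d(e^h\alpha)$ and changes $e^h\alpha$ by an exact form.

Replace $\psi$ by $\psi\circ\Phi$. Along $\partial Z\cap\{c\notin I'\}$ the form $d\vartheta$ is now flat, and the pull-back of $\vartheta$ is exact. Subtracting the differential of a small function, obtained by integrating $\vartheta$ in the normal direction, we make $\vartheta$ itself flat there. Therefore
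\[ \Lambda=c\,dw+\vartheta \]
is a smooth primitive of $\Om_1$ on the part $|x|<b$ of $\widehat W-\widehat K$, and its pull-back to $R-\widehat K$ is real.

Choose $b'<b$ with $f(b')<c_2$. Apply Lemma \ref{darboux} on thin pseudoconvex neighbourhoods of the hypersurfaces $x=\pm b'$, which are disjoint from $R$. Cut off the resulting diffeomorphisms and functions on the side facing $R$. This changes nothing near $R$ and makes $\vartheta=0$ near $x=\pm b'$. We extend $\vartheta$ by zero beyond these hypersurfaces. Now $\Om_1$ is a twistor form on all of $W$, and equals $\Om$ near both ends.

\underline{Step 2} (regluing the ends). Let $A$ be a thin annulus around $C$, disjoint from $I'$. Over $A$ the form $\Lambda$ is smooth on the pseudoconvex set $\widehat W$, and Lemma \ref{darboux} gives $\Psi$ with $\Psi^*\Lambda-c\,dw$ exact. Near the end $x=b$ the maps
\[ T_0=\Psi^{-1},\qquad T_1=\Psi^{-1}\circ N_0 \]
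are exact. After subtracting a holomorphic function of $c\in D$ from $w$, this end is $\{\im w=0\}$. This change of coordinates is exact and commutes with every $N_a$, so Lemma \ref{kam} applies, with the operator $\mathcal L$ of Lemma \ref{outer}. Shrink $A$, and shrink $D$ to the disc bounded by the outer circle of $A$. We obtain exact maps $G$ and $H$ close to the identity, and a small function $a$ on $A$, such that
\[ HT_1G=N_aHT_0,\qquad a^\inn=\mathcal La^\out . \]
Here $G$ is defined near the end $x=b$ over all of $D$, and $H$ is defined over $A$ from one end to the other. By the second equation, $a$ extends to the function of Lemma \ref{outer}.

We now compare two maps. Let $E_0$ be an embedding of $\widehat W$, close to the identity, which equals $N_0GN_0^{-1}$ near $x=b-L$ and is the identity for $x\ge-b$. Over $A$ put
\[ E_1(c,w)=\Psi H^{-1}\big(c,\,w+a'(c)n(x)\big), \]
where $n$ is a fixed function with $n=0$ for $x\ge-b$ and $n=1$ near $x=b-L$. Both maps satisfy $E_jN_0=N_0GE_j$ near the end $x=b$. Hence $\Om_2=E_0^*\Om_1$ and $E=E_0^{-1}E_1$ descend to the quotient in which the ends are identified by $N_0$. Near $R$ we have $\Om_2=\Om_1$. Over $A$ we have
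\begin{equation}\label{match}
E^*\Om_2=\Om+a'(c)\,dc\wedge\kappa,
\end{equation}
where $\kappa=dn$ is a real 1-form on $\R/L\Z$ supported in $\{f\le c_1\}$.

\underline{Step 3} (keeping the boundary value real). Over $A$, both $R$ and $E(R)$ are Lagrangian for the real symplectic form $\im\Om_2$. Near $R$ we have $E=\Psi H^{-1}$, so $\im\Lambda$ is exact on both surfaces. In a Weinstein neighbourhood of $R$, the surface $E(R)$ is therefore the graph of the differential of a small function. Cutting off this function gives a Lagrangian surface $R'$ which equals $R$ over the inner part of $A$ and $E(R)$ over the outer part.

Choose an embedding $E'$, close to the identity, which is the identity over $D-A$ and the inner part of $A$, equals $E$ over the outer part, and maps $R$ to $R'$. Then $\Om_3=(E')^*\Om_2$ pulls back to a twistor form on $Z\cap\{c\in D\}$, close to $\Om$. For $c$ near $\partial D$ it equals \eqref{match}. Its boundary value is $d(e^h\alpha)$ where $c\in I'$. Where $c\notin I'$, it is the pull-back of an area form on $R$, so its characteristics are the original closed geodesics.

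\underline{Step 4} (extension to $Z$). Put $\Om'=\Om_3$ for $c\in D$ and $\Om'=-\iota^*\Om_3$ for $c\in-D$. We cannot use \eqref{match} on the rest of $Z$, because $a'$ jumps across $[-c_2,c_2]$. We move this jump to the boundary.

Choose a real function $k$ on $\R/L\Z$ such that $\kappa_0=\kappa+dk$ is supported in $\{f>c_2\}$. Let $\chi$ be an even cut-off on $\C$, equal to $1$ near $[-c_2,c_2]$ and supported close to this interval. Put
\[ u(c)=(1-\chi(c))\,a'(c)+i\chi(c)\,(\im a')(\re c). \]
By Lemma \ref{outer}, $u$ is even, small, and smooth across the real axis. On the real axis $\im u=\im a'$, and $u=0$ on $[-c_1,c_1]$. For $c\notin\pm D$ define
\[ \Om'=\Om+dc\wedge\big(a'(c)\kappa_0-d(u(c)k(x))\big). \]
Over the support of $\kappa_0$, the values $c\in[-c_2,c_2]$ are taken only on $\partial Z$, and near such a point $c$ maps $Z$ into one closed half-plane. So $\Om'$ is smooth and closed. It is divisible by $dc$, so $\Om'\wedge\Om'=0$. Where $\chi=0$ it equals \eqref{match}. Hence it agrees with $\Om_3$ near $\partial D$, and $\mu^2\Om'$ is smooth at $\mu=0$. Its boundary value is
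\begin{equation}\label{bv}
\om'=d\alpha+dc\wedge\big((a'-u)\kappa_0+u\kappa\big).
\end{equation}
This form is real: $a'-u$ is real for real $c$, and $|c|\le c_1$ at boundary points over the support of $\kappa$. Finally, $\Om'$ is odd and $\mu^2\Om'$ is close to $\mu^2\Om$.

\underline{Step 5} (conclusion). Proposition \ref{reconstruct} gives a metric $g'$ close to $g$ whose geodesic flow is orbit equivalent to the flow of the vector field $X'\in\ker\om'$ with $e^h\alpha(X')=1$. On $K$, this is the Reeb field of $e^h\alpha$. On the rest of $Y\cap\{c\in\pm D\}$ it is the geodesic field of $g$. On the remainder of $Y$, the form \eqref{bv} is rotation invariant and satisfies $\om'\wedge dc=0$. So outside $K$ the field $X'$ preserves $c$ and commutes with the rotations, and its entropy there vanishes by $(*)$.
\end{proof}

\appendix

\section{}\label{app}

Here we prove the gluing lemma used in Section \ref{torus}, whose notation we keep. Put
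\[ A_t=\{r-t<|c-c_0|<r+t\},\quad D_t=\{|c-c_0|<r+t\},\quad S_t=\{|\im w|<t\}. \]
Fix $s>0$ so small that $5s<r$, $\overline{D_{5s}}\subset D$ and $\im\Theta>10s$ on $D_{5s}$. Of the real-linear operator $\mathcal L$ we use only the bound $\sup_D|\mathcal La^\out|\le\mathrm{const}\cdot\sup_C|a^\out|$.

\begin{lemma}\label{kam}
Let $T_0,T_1$ be exact maps on $A_{5s}\times S_{5s}$, close to $\id$ and $N_0$ respectively. Then there are exact maps close to the identity,
\[ G\text{ on }D_{2s}\times S_{2s},\qquad H\text{ on }\{c\in A_{2s},\ -2s<\im w<\im\Theta(c)+2s\}, \]
and a small holomorphic function $a$ on $A_{2s}$, such that $a^\inn=\mathcal La^\out$ and $HT_1G=N_aHT_0$ on $A_s\times S_s$.
\end{lemma}

\begin{proof}
We use a Newton iteration. Write $Pa=a^\inn-\mathcal La^\out$. For a holomorphic function $e(c,w)$, let $X_e=(-\partial_we,\partial_ce)$ be its Hamiltonian field and $\langle e\rangle(c)$ its mean over real $w$.

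At each stage we have $t\in[3s,4s]$, a small function $a$ on $A_t$ with $Pa=0$, and exact maps $T_0,T_1$ on a domain $U_t$. The domain is adapted to $T_0$: the map $(c\circ T_0,w)$ sends $U_t$ biholomorphically onto $A_t\times S_t$. We assume that $T_0$ is $\e_0$-close to the identity in $C^1$, for a small fixed $\e_0$. Put
\[ \widehat U_t=U_t\cup(D_0\times S_t),\qquad V_t=T_0(U_t). \]
Let $V_t^+$ be the region over $A_t$ between the lower boundary of $V_t$ and the upper boundary of $N_a(V_t)$. Decreasing $t$ by $d$ moves the boundaries of all these domains inwards by a distance comparable to $d$.

The error is the exact map $\mathcal E=N_a^{-1}T_1T_0^{-1}$ on $V_t$. Write $\mathcal E=(c+u,w+v)$ with $|u|,|v|\le\e$. Exactness gives a holomorphic function $e$ with $de=v\,dc-u\,dw-u\,dv$. After decreasing $t$ by $d\gg\e$, we have $e=O(\e)$ and $\mathcal E=\id+X_e+O(\e^2/d)$.

We claim that there is a holomorphic $F=O(\e)$ on $\widehat U_t$ with
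\begin{equation}\label{mean}
Pa_1=0,\qquad\text{where }a_1=\langle e+F\circ T_0^{-1}\rangle .
\end{equation}
For a bounded holomorphic function $\delta$ on $D_t$, put $\tilde\delta=\delta\circ c\circ T_0$ on $U_t$, and take its Laurent splitting at $C$ for each fixed $w$. On $A_s\times S_t$ we have $\tilde\delta-\delta=O(\e_0\|\delta\|)$. Hence $\tilde\delta^\out=(\tilde\delta-\delta)^\out$ is $O(\e_0\|\delta\|)$ for $|c-c_0|\ge r-s/2$. The function $F_\delta=\tilde\delta^\inn=\tilde\delta-\tilde\delta^\out$ is holomorphic and $O(\|\delta\|)$ on all of $\widehat U_t$, and
\[ P\langle F_\delta\circ T_0^{-1}\rangle=\delta+O(\e_0\|\delta\|)\qquad\text{on }D_t . \]
The left side is thus an invertible real-linear function of $\delta$, with uniformly bounded inverse. This solves \eqref{mean} without loss of domain.

Split $e+F\circ T_0^{-1}-a_1=e_++e_-$ into its positive and negative Fourier modes in $w$. Then $e_+$ extends upwards from $V_t$ and $e_-$ downwards, both $O(\e)$ and exponentially decaying. So
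\[ k=\sum_{j\ge0}e_+\circ N_a^{j}-\sum_{j\ge1}e_-\circ N_a^{-j} \]
is holomorphic and $O(\e)$ on $V_t^+$, and $k-k\circ N_a=e_++e_-$. Replace $(T_0,T_1,a)$ by
\[ \big(\exp X_k\circ T_0,\ \ \exp X_k\circ T_1\circ\exp X_F,\ \ a+a_1\big). \]
The new error is
\[ \exp(-X_{a_1})\circ\exp X_{k\circ N_a}\circ\mathcal E\circ\exp X_{F\circ T_0^{-1}}\circ\exp(-X_k). \]
Its first-order part has the Hamiltonian $-a_1+k\circ N_a+e+F\circ T_0^{-1}-k=0$. By Cauchy's estimates there is a fixed $m$ such that, if $\e\ll d^m$ and $t$ is decreased by a further $d$, all corrections are $O(\e/d^m)$ in $C^2$ and the new error is $O(\e^2/d^m)$. The new adapted domain lies in the old one, because $T_0$ moves by much less than $d$.

Start with $t=4s$ and $a=0$, and use $d=2^{-n-2}s$ at the $n$-th stage, $n\geq1$. If the initial error is small, the errors decay superexponentially and the sum of all corrections is small. The assumption involving $\e_0$ therefore persists. The products $H=\lim\exp X_{k_n}\cdots\exp X_{k_1}$ and $G=\lim\exp X_{F_1}\cdots\exp X_{F_n}$, and the functions $a$, converge on the stated domains. The limits satisfy both equations.
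\end{proof}

\end{document}
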